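\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\bH{{\mathbf H}}\def\bh{{\mathbf h}}\def\bt{{\mathbf t}}
\def\bv{{\mathbf v}}\def\by{{\mathbf y}}\def\bz{{\mathbf z}}
\def\grd{{\mathfrak d}}\def\Nm{{\rm Nm}}\def\eps{\varepsilon}

\begin{document}

\title{Norms as products of linear and quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

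\begin{abstract}
Let $K/F$ be any extension of number fields, and let $P$ be a polynomial over $F$ with arbitrarily many irreducible factors, each of which is linear, quadratic or a complete norm form. Suppose that the factors have distinct vertices, except that $\kappa$ quadrics may share a vertex when all members of their pairwise pencils have rank at least $8\kappa-5$. We show that the Brauer--Manin obstruction controls the Hasse principle and weak approximation for the representation of $P$ by a norm from $K$. The proof combines descent with estimates for box norms.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F$ is a number field, $K/F$ is a field extension of degree $n\geq2$, and $N(\bz)$ is its norm form in a chosen basis. Given a non-constant polynomial $P\in F[t_1,\ldots,t_r]$, we study the affine hypersurface $X$ with equation
\begin{equation}\label{main}
P(\bt)=N(\bz).
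\end{equation}
A conjecture of Colliot-Th\'el\`ene predicts that the rational points of a smooth and proper model of $X$ are dense in its Brauer--Manin set.

After the work of \cite{HS,CHS} on two linear factors over $\Q$, Schindler and Skorobogatov \cite{SS} proved this for every $F$ when $P$ is a product of powers of $2r$ sufficiently general linear polynomials. Browning and Matthiesen \cite{BM} treated any number of linear factors for $F=\Q$ and $r=1$. Kai's theorem \cite{Kai} on prime elements extends the method of \cite{HSW} to all $F$, which covers linear factors in one variable when $K/F$ is cyclic. A single quadratic factor is considered in \cite{BH,DSW,HWW}. Achenjang and Woo \cite{AW} recently allowed one definite quadratic factor alongside the linear ones, for $F=\Q$, $r=1$ and suitable $K$, such as quadratic fields. Several quadrics can be handled by the circle method, but only if their number is bounded in terms of $r$. For example, Rydin Myerson \cite{RM} needs $9\kappa$ variables for a smooth system of $\kappa$ quadrics over $\Q$; see also \cite{KY}.

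We allow arbitrary $F$ and $K$, and an unbounded number of non-linear factors. The \emph{vertex} of a form $G$ on $F^{r+1}$ is the subspace of vectors $v$ such that $G(x+v)=G(x)$ identically. We call $G$ a \emph{complete norm form} if $G=cN_{E/F}\circ\ell$, where $c\in F^*$ and $\ell$ is an $F$-linear map of $F^{r+1}$ onto a finite extension $E$ of $F$. Its vertex is $\ker\ell$. Linear forms and irreducible quadratic forms of rank $2$ are complete norm forms.

\smallskip
Condition I. {\em The homogenisation of each irreducible factor of $P$ is a complete norm form or a quadratic form. If $\kappa\geq2$ pairwise non-proportional forms among these have the same vertex, then they are quadratic, and every non-zero form in the pencil spanned by two of them has rank at least $8\kappa-5$.}
\smallskip

\begin{theorem}\label{thm1}
Suppose that $P$ satisfies Condition I. Then the rational points of any smooth and proper model of $X$ are dense in its Brauer--Manin set. If $X$ has a smooth $F$-point, then $X(F)$ is Zariski dense in $X$.
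\end{theorem}

Condition I places no restriction on the linear factors. So the main theorem of \cite{SS} holds with no bound on their number and no general position hypothesis. Here are three further cases.

\begin{corollary}\label{cor}
Let $P$ be a product of powers of any number of linear polynomials and of quadratic polynomials $Q_1,\ldots,Q_s$. The conclusion of Theorem \ref{thm1} holds if

{\rm (i)} $s\leq1$, or

{\rm (ii)} $s$ is arbitrary and $Q_i(\bt)=q_i(\bt-{\mathbf a}_i)$, where the $q_i$ are non-degenerate quadratic forms and the ${\mathbf a}_i\in F^r$ are distinct, or

{\rm (iii)} $r\geq 8s-5$, and the projective quadrics defined by the $Q_i$ are smooth and pairwise transversal.
\end{corollary}

Already for $r=3$, case (ii) contains polynomials with arbitrarily many absolutely irreducible quadratic factors. We do not prove the conjecture for all $P$, nor for all products of quadrics. For instance, when $r=1$ Condition I permits only one irreducible quadratic factor.

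Descent leads to the following varieties. For $1\leq i\leq k$ let $\Phi_i:F^{r+1}\to E_i$ be either an $F$-linear map onto a finite extension $E_i$ of $F$, or a quadratic form of rank at least $3$, in which case $E_i=F$. Let $Z_i$ be the kernel or the radical of $\Phi_i$, and put $L_i=K\otimes_FE_i$. For $\varrho_i\in E_i^*$ let $\cY$ be the $F$-variety
\begin{equation}\label{torsor}
\Phi_i(x)=\varrho_iN_{L_i/E_i}(y_i)\neq0,\qquad 1\leq i\leq k.
\end{equation}

Condition II. {\em If $\kappa\geq2$ of the spaces $Z_i$ coincide, then the corresponding $\Phi_i$ are quadratic, and every non-trivial linear combination of two of them has rank at least $8\kappa-5$.}

\begin{theorem}\label{thm2}
Under Condition II the set $\cY(F)$ is dense in $\prod_\nu\cY(F_\nu)$, where $\nu$ runs over the places of $F$.
\end{theorem}

We count solutions of (\ref{torsor}) in which each $y_i$ has several small prime factors of prescribed sizes. The Cauchy--Schwarz inequality bounds the error term by a box norm along certain subspaces. We enlarge these subspaces by means of symmetries: multiplication by the small factors when $\Phi_i$ is linear, and reflections when $\Phi_i$ is quadratic. Reflections also separate quadrics with a common vertex. We then lower the order of the norm until only major arcs remain. No nilsequences are needed.

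Several of the tools are borrowed. Small factors of a norm form were exploited in related problems by Frantzikinakis and Host \cite{FH}, and were combined with concatenation by Green and Sawhney \cite{GS}. Concatenation originates with Tao and Ziegler \cite{TZ}, and Lemma \ref{smooth} is a variant of the arguments in \cite{Kuca,DKKST}. Lemma \ref{lower} adapts the degree lowering method of Peluse and Prendiville \cite{PP}. The passage to a dual function in Theorem \ref{inverse} is the device that Manners \cite{Man} calls stashing. For polynomial progressions we quote a theorem of Kravitz, Kuca and Leng \cite{KKL}.

Section 2 derives Theorem \ref{thm1} and Corollary \ref{cor} from Theorem \ref{thm2}, which is proved in Section 3.

\section{Descent}

Write $P=c\prod_iN_{E_i/F}(P_i)^{e_i}$, where $P_i\in E_i[\bt]$ is absolutely irreducible and the polynomials $N_{E_i/F}(P_i)$ are the distinct irreducible factors of $P$. For $\varrho_i\in E_i^*$ let $\cV$ be the variety given by the equations
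$$P_i(\bt)=\varrho_iN_{K\otimes_FE_i/E_i}(y_i)\neq0.$$

\begin{theorem}[{\cite[Thm.~2.1]{SS}}]\label{descent}
If $\cV$ satisfies the Hasse principle and weak approximation for every choice of the $\varrho_i$, then the rational points of any smooth and proper model of $X$ are dense in its Brauer--Manin set.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Condition I we can take $P_i(\bt)=\Phi_i(1,\bt)$, with maps $\Phi_i$ that satisfy Condition II. Adjoin the form $\Phi_0=x_0$, with $E_0=F$ and $\varrho_0=1$. Its kernel differs from every $Z_i$, so Condition II still holds. The substitution
$$t_j=x_j/x_0,\qquad y_i\mapsto y_i/y_0^{\deg\Phi_i}\quad(i\geq1)$$
identifies the resulting variety $\cY$ with $\cV\times R_{K/F}({\mathbb G}_m)$. Hence $\cV$ satisfies the Hasse principle and weak approximation by Theorem \ref{thm2}, and Theorem \ref{descent} applies.

The variety $X$ is geometrically rational. So the Brauer group of a smooth and proper model is finite modulo constants, and the Brauer--Manin set is open. If $X$ has a smooth $F$-point, this set is non-empty, and Zariski density follows.
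\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The vertex of an irreducible quadratic form is not a hyperplane, which gives (i). In (ii) the vertex of $Q_i$ is spanned by $(1,{\mathbf a}_i)$. For (iii), a pencil of quadrics in ${\mathbb P}^r$ whose base locus is smooth of codimension $2$ has all its members of rank at least $r$.
\end{proof}

\section{Counting solutions}

\subsection{Preliminaries}
We work with a parameter $B\to\infty$, and put
$$T_0=\exp((\log B)^{1/10}),\qquad T_j=T_0^{M^j},$$
where $M$ is a large constant. The letter $T$ stands for a fixed power $T_0^c$ with $c\geq1$. Thus $\log B=T^{o(1)}$ and $T=B^{o(1)}$. A quantity is \emph{negligible} if it is $O(T_0^{-C})$ for every $C$. In expressions such as $T^{O(1)}$ the exponent may depend on the fields, the forms, and the orders of the norms below, but not on $c$ or $M$. We write $u\gtrsim v$ for $u\geq T^{-O(1)}v$, and $\E$ for an average.

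Each lattice $\Lambda$ comes with a $\Z$-basis and the corresponding maximum norm, and $\Lambda[Y]=\{x\in\Lambda:|x|\leq Y\}$. A \emph{progression} is a product of arithmetic progressions in the coordinates. A function on $\Lambda$ has \emph{range} $Y$ if it is bounded by $1$ and supported on $\Lambda[O(Y)]$; ranges will lie between $B^{1/2}$ and $B^2$. A rational vector or matrix has \emph{height} at most $T$ if the numerators and denominators of its entries are at most $T$. A subspace has height at most $T$ if it is spanned by such vectors. We write $\Nm$ for the absolute norm.

The first lemma is the fundamental lemma of sieve theory \cite[Ch.~6]{FI}, applied with level $Y^{1/4}$.

\begin{lemma}\label{sieve}
Take a box in $\R^D$ of volume $V$ with sides at least $Y$, a residue class modulo $q\leq Y^{1/4}$, and $2\leq z\leq Y$. For each prime $p\leq z$ not dividing $q$, permit a set of classes modulo $p$ of density $\theta_p>0$, where $\theta_p=1-O(1/p)$. Then the box contains
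$$Vq^{-D}\big(1+O(e^{-c\log Y/\log z})\big)\prod_p\theta_p$$
permitted integer points in the given class, for a constant $c>0$.
\end{lemma}

\begin{lemma}\label{moments}
Let $L$ be an \'etale algebra over a number field $E$ of degree $d$. Let $r_L(b)$ be the number of $y\in\cO_L[B^3]$ with $N_{L/E}(y)=b$. For $1\leq Y\leq B^3$ and each $j\geq1$ we have
$$\sum_{0\neq b\in\cO_E[Y]}r_L(b)^j\ll_jY^d(\log B)^{O_j(1)}.$$
\end{lemma}

\begin{proof}
By the unit theorem, an ideal of finite index in $\cO_L$ or $\cO_E$ has at most $(\log B)^{O(1)}$ generators of size at most $B^3$. Since $y$ divides $b$, we get $r_L(b)\ll(\tau(b)\log B)^{O(1)}$, where $\tau$ counts ideal divisors. Now use the bound $\sum_{\Nm\,\grd\leq x}\tau(\grd)^j\ll_jx(\log 2x)^{O_j(1)}$.
\end{proof}

\subsection{Box norms}
Let $f$ be a function on a finite abelian group. Write $\cC$ for complex conjugation, $\Delta_hf(x)=f(x)\overline{f(x+h)}$, and $\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_s}$. Given probability measures $\mu_1,\ldots,\mu_s$, choose $h_l^0,h_l^1$ independently according to $\mu_l$, and put $h_l=h_l^1-h_l^0$. Define
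\begin{equation}\label{box}
\|f\|_{\mu_1,\ldots,\mu_s}^{2^s}=\E_{x,\bh}\Delta_\bh f(x)
=\E_x\,\E\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f\Big(x+\sum_lh_l^{\omega_l}\Big).
\end{equation}
The inner average on the right is non-negative. It is standard that this is a seminorm, that it dominates $|\E f|$, and that it satisfies the Gowers--Cauchy--Schwarz inequality
$$\Big|\E_{x,\bh}\prod_\omega f_\omega(x+\omega\cdot\bh)\Big|\leq\prod_\omega\|f_\omega\|_{\mu_1,\ldots,\mu_s}.$$
A subgroup in the subscript stands for its uniform measure, and $s$ copies of the whole group give the Gowers norm $U^s$. If $\mu_1$ is supported on a subgroup $H$ and is bounded by $C/|H|$, then
\begin{equation}\label{compare}
\|f\|_{H,\mu_2,\ldots,\mu_s}^{2^s}\leq\|f\|_{\mu_1,\ldots,\mu_s}^{2^s}\leq C\|f\|_{H,H,\mu_2,\ldots,\mu_s}^{2^s}.
\end{equation}
The first inequality holds because averaging over $H$ decreases $L^2$-norms. For the second, note that $\|g\|_{\mu_1}^2\leq C\,\E_{h\in H}|\E\Delta_hg|\leq C\|g\|_{H,H}^2$, and average over $g=\Delta_{h_2}\cdots\Delta_{h_s}f$.

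Let $\bH=(H_1,\ldots,H_s)$ be a list of subgroups, with $s\geq2$. A function has \emph{type} $\bH$ if it is an average of functions
$$x\mapsto\E_{h_l\in H_l}\prod_{\omega\neq0}f_\omega(x+\omega\cdot\bh),\qquad|f_\omega|\leq1.$$
If $G$ has type $\bH$, then $|\E fG|\leq\|f\|_\bH$, and $G$ also has the type of any list containing $\bH$. Characters have type $\bH$, and so do functions bounded by $1$ that are invariant under some $H_l$. The functions of type $\bH$ are closed under translation, conjugation and multiplication. To see the last point, shift the averaging variables of both factors by a common $\bh$.

For $|f|\leq1$ the choice $f_\omega=\cC^{|\omega|}f$ gives a function $\cD_\bH f$ of type $\bH$, with $\E f\,\cD_\bH f=\|f\|_\bH^{2^s}$.

\begin{lemma}\label{smooth}
If $|f|\leq1$ and $G$ has type $\bH'=(H_1',\ldots,H_t')$, then
$$|\E\,G\,\cD_\bH f|\leq\|f\|_{H_2,\ldots,H_s,H_1+H_1',\ldots,H_1+H_t'}.$$
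\end{lemma}

\begin{proof}
Fix $h\in H_1$ and apply the Gowers--Cauchy--Schwarz inequality in the remaining variables $\bh=(h_2,\ldots,h_s)$. The function at the vertex $0$ is $G(x)\overline{f(x+h)}$. By H\"older's inequality,
$$|\E\,G\,\cD_\bH f|^{2^{s-1}}\leq\E_\bh\E_x\Delta_\bh G(x)\overline{u_\bh(x)},
\qquad u_\bh(x)=\E_{h\in H_1}\Delta_\bh f(x+h).$$
Since $\Delta_\bh G$ has type $\bH'$, the right side is at most $\E_\bh\|u_\bh\|_{\bH'}$. The function $u_\bh$ is $H_1$-invariant and is an average of translates of $\Delta_\bh f$. Hence
$$\|u_\bh\|_{\bH'}=\|u_\bh\|_{H_1+\bH'}\leq\|\Delta_\bh f\|_{H_1+\bH'}.$$
H\"older's inequality in $\bh$ completes the proof.
\end{proof}

We regard a function of range $Y$ on $\Lambda$ as a function on $\Lambda/p\Lambda$, where $p$ is a prime between $CY$ and $2CY$ for a large constant $C$. Our lists consist of non-zero subspaces of $\Lambda\otimes\Q$, reduced modulo $p$. All heights are $B^{o(1)}$, so reduction commutes with the sums and linear maps that occur. The indicator function of a progression in $\Lambda[p/3]$ is a linear combination of characters whose coefficients have total mass $(\log B)^{O(1)}$. To \emph{remove} such a cut-off is to expand it in this way and keep the character that contributes most.

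A \emph{move} replaces one member of a list of length $s$ by $s$ subspaces of larger dimension. Suppose that a move is available at each member lacking a given property, and that the whole space has this property. Always move at such a member of least dimension. This creates no new member of that dimension and at most doubles the length. So all members have the property after a number of moves bounded in terms of $s$ and the rank of $\Lambda$.

\subsection{Convolutions}
In this subsection $\cO$ is the ring of integers of a number field $E$ of degree $d$. A \emph{multiplier set of size} $A$ is a set $\cA\subset\cO$ of at least $A^d/\log B$ pairwise coprime elements, all of whose conjugates have absolute value $\asymp A$. If $g$ has range $Y$ and $g(0)=0$, put
$$(\cA*g)(x)=\sum_{a\in\cA,\ a\mid x}g(x/a).$$
This vanishes at $0$, and is $O(\log B)$ times a function of range $AY$. Such logarithmic factors will be absorbed into powers of $T$.

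The torus $\widehat\cO={\rm Hom}(\cO,\R/\Z)$ is an $\cO$-module. Let $\|\psi\|$ be the distance from $\psi\in\widehat\cO$ to $0$, so that $\|a\psi\|\ll|a|\|\psi\|$. Put $\widehat g(\psi)=\sum_bg(b)e(\psi(b))$, where $e(x)=e^{2\pi ix}$. A function $g$ of range $Y$ is \emph{$T$-biased} if there are $\psi\in\widehat\cO$ and a positive integer $q$ with
$$q\leq T,\qquad\|q\psi\|\leq T/Y,\qquad|\widehat g(\psi)|\geq Y^d/T.$$
The first two conditions allow us to write $\psi=\psi_0+\psi_1$, where $q\psi_0=0$ and $\psi_1$ is a real linear form with coefficients $O(T/Y)$.

\begin{lemma}\label{lower}
Let $t\geq0$, and let $\cA$ be a multiplier set of size $A=T^M$, with $M$ sufficiently large. Let $g$ have range $Y$, with $g(0)=0$, and suppose that $f=\cA*g$ satisfies $\|f\|_{U^{t+2}}\gtrsim1$. If $t\geq1$, then $\|g\|_{U^{t+1}}\geq A^{-O(1)}$. If $t=0$, then $g$ is $A^{O(1)}$-biased.
\end{lemma}

\begin{proof}
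We have $\|f\|_{U^{t+2}}^{2^{t+2}}=\E_\bh\|\Delta_\bh f\|_{U^2}^4$. By Parseval's identity there are a map $\phi:\cO^t\to\widehat\cO$ and a function $c$ of range $AY$ such that
$$\Big|\sum_{\bh,x}c(\bh)\Delta_\bh f(x)e(\phi(\bh)(x))\Big|\gtrsim(AY)^{d(t+1)}.$$
Expand the factor $f(x)$ as $\sum_{ab=x}g(b)$. Replace $\bh$ by $\bh+a\bv$ and $b$ by $b-\sum v_l$, and average over $\bv\in\cO[Y]^t$. The factor indexed by $\omega\neq0$ is now evaluated at
$$ab+\omega\cdot\bh-a\sum_{l:\,\omega_l=0}v_l,$$
so it is independent of some $v_l$. For fixed $(a,\bh,b)$, these factors are removed by $t$ applications of the Cauchy--Schwarz inequality, which duplicate $\bv$ into $\bv^0,\bv^1$. Now sum over $b$, take absolute values, and fix $\bv^0$. Rename $\bh+a\bv^0$ as $\bh$, and $\bv^0-\bv^1$ as $\bv$. We find that
\begin{equation}\label{spec}
|\widehat{\Delta_\bv g}(a\,\partial(a,\bh,\bv))|\gtrsim Y^d,\qquad
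\partial(a,\bh,\bv)=\sum_\omega(-1)^{|\omega|}\phi(\bh-a\,\omega\bv),
\end{equation}
for a proportion $\gtrsim1$ of the triples with $|a|\ll A$, $|\bh|\ll AY$ and $|\bv|\ll Y$. Here $\omega\bv=(\omega_lv_l)_l$.

By the large sieve inequality, the frequencies at which $|\widehat{\Delta_\bv g}|\gtrsim Y^d$ are covered by $T^{O(1)}$ balls of radius $1/Y$ centred at such frequencies. So for $\gtrsim Y^{dt}$ values of $\bv$ there is a frequency $\psi_\bv$ with $|\widehat{\Delta_\bv g}(\psi_\bv)|\gtrsim Y^d$ such that
\begin{equation}\label{close}
\|a\,\partial(a,\bh,\bv)-\psi_\bv\|\leq1/Y
\end{equation}
on a set $S_\bv$ of pairs $(a,\bh)$ of density $\gtrsim1$.

Fix such a $\bv$. For $\omega\in\{0,1\}^t$ let $\mu_\omega$ be the image of the uniform measure on $\cO[A]$ under $u\mapsto(u,u\,\omega\bv)$. Embed the range of $(a,\bh)$ in a finite group of comparable size. The box norm of the indicator of $S_\bv$ along the $2^t$ measures $\mu_\omega$ is at least its mean. Thus a random parallelepiped with edges $(u_\omega,u_\omega\,\omega\bv)$ lies in $S_\bv$ with probability $\gtrsim1$. The first coordinates of its vertices are $a_\eta=a+\sum_\omega\eta_\omega u_\omega$, where $\eta_\omega\in\{0,1\}$. The polynomial
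$$\Theta=\sum_\eta(-1)^{|\eta|}\prod_{\eta'\neq\eta}a_{\eta'}$$
in $a$ and the $u_\omega$ is non-zero, as one sees by setting $a=0$. It therefore vanishes with probability $O(1/A)$, and we can choose a parallelepiped in $S_\bv$ with $\Theta\neq0$.

The term of $\partial$ indexed by $\omega$ in (\ref{spec}) is constant along the edge indexed by $\omega$. So the alternating sum of $\partial$ over the vertices is zero. Multiply (\ref{close}) at the vertex $\eta$ by $\prod_{\eta'\neq\eta}a_{\eta'}$, and take the alternating sum. This gives $\|\Theta\psi_\bv\|\leq A^{O(1)}/Y$. Hence $\|q\psi_\bv\|\leq A^{O(1)}/Y$ for $q=\Nm\,\Theta\leq A^{O(1)}$. The case $t=0$ follows.

Frequencies of this kind are covered by $A^{O(1)}$ balls of radius $1/(AY)$. So there is a single $\psi$ with
$$\sum_\bv|\widehat{\Delta_\bv g}(\psi)|^2\geq A^{-O(1)}Y^{d(t+2)}.$$
The left side is a sum over parallelepipeds of dimension $t+1$, with $g\,e(\psi)$ at two vertices and $g$ at the others, up to conjugation. If $t\geq1$, it is $O(Y^{d(t+2)}\|g\|_{U^{t+1}})$ by the Gowers--Cauchy--Schwarz inequality.
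\end{proof}

\begin{proposition}\label{typeII}
Let $J$ and $M$ be sufficiently large in terms of $s$ and $d$. For $j_0<j<j_0+J$ let $\cA_j$ be a multiplier set of size $T_j$. Let $\beta$ have range $Y$, with $\beta(0)=0$, and let $R$ be its convolution with all the $\cA_j$. Suppose that $\|R\|_\bH\geq1/T_{j_0+1}$ for a list $\bH$ of length at most $s$ and height at most $T_{j_0+1}$. Then $\beta$ is $T_{j_0+J-1}$-biased.
\end{proposition}

\begin{proof}
Normalise $R$ to be bounded by $1$. We first enlarge the subspaces. Suppose that $\|R\|_\bH\gtrsim1$ and that $\bH$ has height at most $T$, where $T=T_j$. Put $A=T_{j+1}$, and write $R=\cA_{j+1}*g$ with $g$ of range $Y'$. Let $G=\cD_\bH R$. Applying the Cauchy--Schwarz inequality to $\sum_bg(b)\sum_aG(ab)$, we obtain
$$\E_{a,a'\in\cA_{j+1}}\sum_{|b|\ll Y'}G(ab)\overline{G(a'b)}\gtrsim Y'^d.$$
Assume that $H_1\neq E$. For fixed $a'$ and $l$, the elements $a\in E$ with $(a/a')H_l\subset H_1$ form a proper $\Q$-subspace, because $E$ is a field. They make up a proportion $O(A^{-1}\log B)$ of $\cA_{j+1}$. So the inner sum is $\gtrsim Y'^d$ in absolute value for a pair such that $(a/a')H_l\not\subset H_1$ for all $l$.

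Remove the cut-off on $b$, and substitute $x=ab$ in $\cO/p\cO$. Then $G$ has correlation $A^{-O(1)}$ with a function of type $(a/a')\bH$. Lemma \ref{smooth} provides a move at $H_1$. The new list has height at most $T_{j+2}$, and the norm of $R$ along it is at least $1/T_{j+2}$.

After boundedly many moves we have $\|R\|_{U^{s'}}\geq1/T_j$, with $s'$ and $j-j_0$ bounded. Now apply Lemma \ref{lower} successively with $\cA_{j+1},\cA_{j+3},\ldots$, removing one set each time. After $s'-1$ steps, the convolution $g$ of $\beta$ with the remaining sets is $T_{j'}$-biased, with $j'-j_0$ bounded. Finally, $\widehat g(\psi)=\sum_a\widehat\beta(a\psi)$, where $a$ runs over products of one element from each remaining set. The largest term shows that $\beta$ is $T_{j'+1}$-biased.
\end{proof}

\subsection{Quadratic forms}
In this subsection $\cO=\cO_F$ and $d=[F:\Q]$. We write $Q(x,y)$ for the symmetric bilinear form with $Q(x,x)=Q(x)$. A reflection preserves only a thin sublattice. The next lemma shows that suitably chosen sublattices of this kind cover the whole lattice evenly.

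\begin{lemma}\label{cover}
Let $Q_0=w_1^2+c_2w_2^2+c_3w_3^2$, with non-zero $c_2,c_3\in\cO[T]$, and put
$$\Lambda_w=\{u\in\cO^3:Q_0(w)\mid Q_0(u,w)\}.$$
Let $A=T^C$ with $C$ sufficiently large. There is a set $\cW\subset\cO^3[A]$ with $|\cW|\geq A^{3d}/T$ such that all conjugates of $Q_0(w)$ have absolute value at least $A^2/T^2$ for $w\in\cW$, and
$$\E_{w,w'\in\cW}[\cO^3:\Lambda_w+\Lambda_{w'}]\leq1+A^{-c},$$
where $c>0$ depends only on $F$.
\end{lemma}

\begin{proof}
For a small constant $\eta>0$, Lemma \ref{sieve} gives $A^{3d}(\log A)^{-O(1)}$ vectors $w\in\cO^3[A]$ such that $\Nm\,Q_0(w)$ has no prime factor below $A^\eta$. Discard the $O(A^{3d}/T)$ vectors for which a conjugate of $Q_0(w)$ is too small. Discard also the $O(A^{3d-2\eta})$ vectors whose coordinates have a common prime ideal factor. Let $\cW$ be the remaining set. For $w\in\cW$, the element $Q_0(w)$ is coprime to $c_2c_3$ and has $O(1)$ ideal divisors. The map $Q_0(\cdot,w)$ induces an isomorphism $\cO^3/\Lambda_w\cong\cO/Q_0(w)$.

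It follows that $\cO^3/(\Lambda_w+\Lambda_{w'})\cong\cO/\grd$, for a common divisor $\grd$ of $Q_0(w)$ and $Q_0(w')$. The maps $Q_0(\cdot,w)$ and $Q_0(\cdot,w')$ have the same kernel modulo $\grd$, so $w'\in\cO w+\grd\cO^3$. Fix $w$ and $\grd\neq\cO$, and let $\nu$ be the number of such $w'\in\cW$. Put $\Nm\,\grd=\lambda^d$, so that $A^{\eta/d}\leq\lambda\ll TA^2$. It suffices to show that $\lambda^d\nu A^{-3d}\leq T^{O(1)}A^{-c'}$ for a constant $c'>0$.

The lattice $\cO w+\grd\cO^3$ has index $\lambda^{2d}$, and $\grd$ has a fundamental domain of diameter $O(\lambda)$. So $\nu\ll(A+\lambda)^{3d}\lambda^{-2d}$, which suffices when $\lambda\leq A^{4/3}$.

For larger $\lambda$ consider the vector product $w\times w'$. It has size $O(A^2)$, lies in $\grd\cO^3$, and is determined by two of its coordinates. It determines $w'$ up to a multiple $aw$. Here $a\in\cO$ because $w$ is primitive, and $|a|\leq T^{O(1)}$ by the lower bound on $Q_0(w)$. So $\nu\leq T^{O(1)}(1+A^2/\lambda)^{2d}$, which suffices when $\lambda>A^{4/3}$.
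\end{proof}

Let $Q$ be a fixed non-degenerate form on $F^m$, and let $\cB=\cO^m[C_0B]$ for a constant $C_0$. For $Q(w)\neq0$ we have the reflection
$$\sigma_wx=x-2Q(x,w)w/Q(w).$$

\begin{lemma}\label{reflect}
Let $U\subset F^m$ be a non-degenerate $F$-subspace of dimension $3$ and height at most $T$. Let $\varphi,g:F^m\to\C$ be bounded by $1$, with $g$ supported on $\cB$ and $\varphi$ invariant under all $\sigma_w$, $w\in U$. Suppose that $|\sum_x\varphi(x)g(x)|\gtrsim B^{md}$. Let $\Pi$ be a non-zero polynomial of bounded degree on the $\Q$-vector space $U\times U$.

Then there are $w,w'\in U$ of height $T^{O(1)}$ with $\Pi(w,w')\neq0$, and a progression $\cP\subset\cB$, such that $\gamma=\sigma_{w'}\sigma_w$ maps $\cP$ into $\cO^m[2C_0B]$ and
$$\Big|\sum_{x\in\cP}g(x)\overline{g(\gamma x)}\Big|\gtrsim B^{md}.$$
\end{lemma}

\begin{proof}
Choose an orthogonal basis of $F^m$ of height $T^{O(1)}$ whose first three vectors span $U$. Rescale it so that $Q|_U$ is proportional to a form $Q_0$ as in Lemma \ref{cover}, and so that its $\cO$-span $\Lambda^+$ contains $\cO^m$. Apply that lemma with a power of $T$ in place of $T$. Let $\nu_w$ be the indicator of $\Lambda_w\times\cO^{m-3}\subset\Lambda^+$, normalised to have mean $1$. It is invariant under $\sigma_w$.

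For $w\in\cW$ the operator norm of $\sigma_w$ is $T^{O(1)}$, with an exponent independent of $A$. So $\cB$ and all the $\sigma_w\cB$ lie in a cube of side $T^{O(1)}B$. On the points of $\Lambda^+$ in this cube, the mean of $\nu_w\nu_{w'}$ is $[\cO^3:\Lambda_w+\Lambda_{w'}]$ up to a negligible error. Hence $\E_w\nu_w-1$ has mean square $O(A^{-c})$. If $A$ is a sufficiently large power of $T$, it follows that
$$\Big|\sum_x\varphi(x)\E_w\nu_w(x)g(\sigma_wx)\Big|=\Big|\sum_x\varphi(x)g(x)\E_w\nu_w(x)\Big|\gtrsim B^{md}.$$
The Cauchy--Schwarz inequality gives
$$\E_{w,w'}\sum_x\nu_w(x)\nu_{w'}(x)g(\sigma_wx)\overline{g(\sigma_{w'}x)}\gtrsim B^{md},$$
again with an exponent independent of $A$. The pairs with $\Pi(w,w')=0$ have probability $O(T^2/A)$. Every index in Lemma \ref{cover} is at least $1$, so these pairs contribute at most $T^{O(1)}(A^{-1}+A^{-c})B^{md}$. We may therefore fix $A=T^{O(1)}$ and a pair with $\Pi(w,w')\neq0$ whose sum is $\gtrsim B^{md}$.

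Replace $x$ by $\sigma_wx$. Choose $q\leq T^{O(1)}$ so that the weights are periodic modulo $q$ and $q\gamma$ is integral. Split $\cB$ into $T^{O(1)}$ progressions, each lying in one class modulo $q$ and having image under $\gamma$ of diameter at most $C_0B$. Let $\cP$ be the one that contributes most. It contains a point with $\gamma x\in\cB$, so $\gamma\cP\subset\cO^m[2C_0B]$.
\end{proof}

We shall use the following case of \cite[Thm.~1.6]{KKL}. Given $t$ and $e$, there are constants $s$ and $C$ with this property. Let ${\mathbf p}_1,\ldots,{\mathbf p}_t\in\Z^e[u]$ have degree $2$, distinct leading coefficients ${\mathbf a}_l$, and all coefficients at most $V$. Let $f_0,\ldots,f_t$ be bounded by $1$ and supported on $[1,Y]^e$, and let $C\delta^{-C}\leq B'\leq(Y/V)^{1/2}$. Then
\begin{equation}\label{kkl}
\Big|\sum_x\E_{1\leq u\leq B'}f_0(x)\prod_{l=1}^tf_l(x+{\mathbf p}_l(u))\Big|\geq\delta Y^e
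\quad\Longrightarrow\quad
\sum_x\E_\bh\Delta_\bh f_0(x)\geq\frac{\delta^C}{C}Y^e.
\end{equation}
Here $\bh$ is distributed as in (\ref{box}), for the uniform measures on the progressions $\{j{\mathbf a}_l:|j|\leq B'^2\}$, each repeated $s$ times.

\begin{lemma}\label{pattern}
Let $R$ be a function of range $B^2$ on $\cO$, and let $g_1,\ldots,g_t:F\to\C$ be bounded by $1$, with $t\geq1$. Let $p_1,\ldots,p_t$ be distinct non-zero quadratic forms on $\Z^e$ with coefficients in $F$ of height at most $T$. Let $\by$ run over a box in $\Z^e[TB]$ with sides at least $B/T$. If
$$\Big|\E_\by\sum_{b\in\cO}R(b)\prod_lg_l(b+p_l(\by))\Big|\gtrsim B^{2d},$$
then $\|R\|_\bH\gtrsim1$ for a list $\bH$ of bounded length and height $T^{O(1)}$.
\end{lemma}

\begin{proof}
Choose ${\mathbf c}\in\Z^e[T^{O(1)}]$, divisible by all the denominators, such that the $a_l=p_l({\mathbf c})$ are distinct and non-zero. Put $B'=\lfloor BT^{-C'}\rfloor$, with $C'$ large. Replace $\by$ by $\by+u{\mathbf c}$, average over $1\leq u\leq B'$, and fix $\by$. After translating the $g_l$ we obtain
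$$\Big|\sum_b\E_uR(b)\prod_lg_l(b+a_lu^2+a_l'u)\Big|\gtrsim B^{2d},$$
with $a_l'\in\cO$ and an exponent independent of $C'$. The shifts have size at most $B^2$. So we may take the $g_l$ to have range $B^2$, and read the sum in $\cO/p\cO$ with $p\asymp B^2$.

The coefficients $a_l'$ are too large for (\ref{kkl}), so we add variables. Define $\pi:\cO\times\Z^t\to\cO/p\cO$ by $\pi(b,n_1,\ldots,n_t)=b+\sum a_l'n_l$. Put ${\mathbf p}_l(u)=(a_lu^2,u{\mathbf e}_l)$, where ${\mathbf e}_l$ is the $l$-th unit vector. Apply (\ref{kkl}) to $R\circ\pi$ restricted to $(p,2p]^{d+t}$ and the $g_l\circ\pi$ restricted to $[1,3p]^{d+t}$.

The resulting sum, divided by $p^{d+t}$, is the average (\ref{box}) for $R$ along the progressions $\{ja_l:|j|\leq B'^2\}$, up to a boundary error $T^{O(1)}B'^2/p$. So this average is $\gtrsim1$ once $C'$ is large. By (\ref{compare}) we can replace each progression by two copies of the line $\Q a_l$.
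\end{proof}

\begin{proposition}\label{quad}
Let $Q_1,\ldots,Q_\kappa$ be fixed non-degenerate forms on $F^m$, where $m\geq8\kappa-5$. Suppose that every non-trivial linear combination of two of them has rank at least $8\kappa-5$. Let $R_1,\ldots,R_\kappa$ be functions of range $B^2$ on $\cO$, extended by zero to $F$. If
$$\Big\|1_\cB\prod_{j=1}^\kappa R_j\circ Q_j\Big\|_\bH\gtrsim1$$
for a list $\bH$ of bounded length and height at most $T$, then $\|R_1\|_{\bH'}\gtrsim1$ for a list $\bH'$ of bounded length and height $T^{O(1)}$.
\end{proposition}

\begin{proof}
All subspaces and matrices below have height $T^{O(1)}$.

\emph{Step 1: removing $R_\kappa,\ldots,R_2$.} For $i=\kappa,\ldots,1$ we construct a list $\bH$, a bounded family $\Gamma$ in ${\rm GL}_m(F)$ containing the identity once, and $F$-subspaces $U_1,\ldots,U_i$ of codimension at most $4(\kappa-i)$, such that:

(a) $(Q_j\circ\alpha)(u,\cdot)=Q_j(u,\cdot)$ for $j\leq i$, $u\in U_j$ and $\alpha\in\Gamma$;

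(b) $Q_1\circ\alpha\neq Q_1$ for all $\alpha\neq1$ in $\Gamma$;

(c) $f=1_\cB\,\varphi_1\cdots\varphi_i$ satisfies $\|f\|_\bH\gtrsim1$, where $\varphi_j(x)$ is the product over $\alpha\in\Gamma$ of $R_j(Q_j(\alpha x))$, with some of the factors $\alpha\neq1$ conjugated.

The rank of $Q_j$ on $U_j$ is then at least $m-8(\kappa-i)\geq3$. For $i=\kappa$ take $\Gamma=\{1\}$ and $U_j=F^m$.

Suppose that the construction has reached $i\geq2$. By the rank hypothesis, the maps $u\mapsto Q_1(u,\cdot)$ and $u\mapsto Q_i(u,\cdot)$ are linearly independent on $U_i$. Choose a three-dimensional $U\subset U_i$ on which they remain independent and on which $Q_i$ is non-degenerate. These are non-empty Zariski open conditions of bounded degree, so $U$ can be chosen of height $T^{O(1)}$. We use the reflections of $Q_i$ in vectors of $U$. By (a) they preserve $\varphi_i$.

The form $Q_1\circ\sigma_w$ is not constant in $w$. Otherwise $Q_1$ would be invariant under all $\sigma_w\sigma_{w'}$, and so under ${\rm SO}(U)$. This group acts absolutely irreducibly on $U$ and trivially on its orthogonal complement. By Schur's lemma, $U$ would lie in the radical of some $Q_1-cQ_i$, contrary to its choice. Hence there is a non-zero polynomial $\Pi$ of bounded degree whose non-vanishing ensures that $Q_1\circ\sigma_w\neq Q_1\circ\alpha\sigma_{w'}$ for all $\alpha\in\Gamma$.

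Apply Lemma \ref{reflect} with $\varphi=\varphi_i$ and $g=1_\cB\,\varphi_1\cdots\varphi_{i-1}\cD_\bH f$. Replace $\Gamma$ by $\Gamma\sqcup\Gamma\gamma$, which satisfies (b). The sum in the lemma is
$$\sum_xf'(x)\,\cD_\bH f(x)\,\overline{\cD_\bH f(\gamma x)}\,1_\cP(x)1_\cB(\gamma x),$$
where $f'$ is the function in (c) for $i-1$. Since $\gamma\cP\subset\cO^m[2C_0B]$, we may read this sum modulo $p$. Removing the two cut-offs gives (c) for the list $(\bH,\gamma^{-1}\bH)$.

Finally, replace $U_j$ by the subspace of its vectors that are orthogonal to $w$ and $w'$ for both $Q_i$ and $Q_j$. Such vectors are fixed by $\gamma$, and $\gamma x-x\in Fw+Fw'$ for all $x$. This gives (a).

\emph{Step 2: moving the directions.} Now $i=1$. Choose a three-dimensional $U\subset U_1$ that is non-degenerate for $Q_1$, with orthogonal basis $e_1,e_2,e_3$. Let $V$ be the orthogonal complement of $Fe_2+Fe_3$. We claim that $\bH$ can be chosen so that each member meets $V$ non-trivially.

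Suppose that $H_1\cap V=0$, and let $v\neq0$. Then $\sigma_wv\notin H_1$ for some $w\in U$. This is clear if $v\perp U$, as then $\sigma_wv=v\in V$. Otherwise, for $0\neq u\in U$ the function
$$Q_1(u,w)Q_1(v,w)/Q_1(w)$$
on $U$ is non-constant, because $Q_1|_U$ is irreducible. Its trace to $\Q$ is also non-constant, since the conjugates of $w$ are independent variables. So the differences $\sigma_wv-\sigma_{w'}v$ span $U$ over $\Q$. They cannot all lie in $H_1$, which does not contain $e_1$.

Hence there is a non-zero $\Pi$ of bounded degree whose non-vanishing ensures that $\sigma_w\sigma_{w'}H_l\not\subset H_1$ for all $l$. Apply Lemma \ref{reflect} with $\varphi=\varphi_1$ and $g=1_\cB\cD_\bH f$, and remove the cut-offs. Then $\cD_\bH f$ has correlation $\gtrsim1$ with a function of type $\gamma^{-1}\bH$. Lemma \ref{smooth} gives a move at $H_1$, and the claim follows after boundedly many moves.

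\emph{Step 3: a polynomial progression.} Choose non-zero integral vectors $v_l\in H_l\cap V$ of size $T^{O(1)}$. By (\ref{compare}) we may replace $H_l$ by the progression $\{jv_l:1\leq j\leq BT^{-C}\}$. If $C$ is large, the boundary of $\cB$ can be ignored, and we get $\sum_{x\in\cB}\Xi(x)\gtrsim B^{md}$, where
$$\Xi(x)=\E_{j_l^0,j_l^1}\prod_\omega\cC^{|\omega|}\varphi_1\Big(x+\sum_lj_l^{\omega_l}v_l\Big)\in[0,1].$$
Write $x=x'+y$, with $x'\in Fe_2+Fe_3$ and $y\in V$. By (a), the arguments of $R_1$ in $\Xi(x)$ are
\begin{equation}\label{args}
b+(Q_1\circ\alpha)\Big(y+\sum_lj_l^{\omega_l}v_l\Big),\qquad b=Q_1(x').
\end{equation}
By positivity we can let $x'$ and $y$ run independently over boxes of side $T^{O(1)}B$, in lattices with bases of height $T^{O(1)}$.

The equation $Q_1(x')=Q_1(x'')$ has at most $T^{O(1)}B^{2d}$ solutions in the first box. Indeed, after clearing denominators and factorising the differences of squares it becomes $b_1b_2=b_3b_4$, and Lemma \ref{moments} applies with $L=F\times F$. By the Cauchy--Schwarz inequality and positivity, we can therefore replace the sum over $x'$ by a sum over all $b\in F$, with a loss of $T^{O(1)}$.

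The quadratic form in $(y,j_l^0,j_l^1)$ that occurs in (\ref{args}) for $\alpha=1$ and $\omega=0$ differs from all the others. For $\alpha\neq1$ this follows from (a) and (b). For $\alpha=1$ and $\omega\neq0$ it holds because $Q_1|_V$ is non-degenerate. Translate $b$ by this form, combine factors with equal arguments, and apply Lemma \ref{pattern}.
\end{proof}

\subsection{An inverse theorem}
We return to (\ref{torsor}), under Condition II. Put $\Lambda=\cO_F^{r+1}$, and let $D$ be its rank over $\Z$. Write $\cO_i=\cO_{E_i}$, $d_i=[E_i:\Q]$ and $\delta_i=\deg\Phi_i$. Multiplying the equations by integers, we assume that the $\varrho_i$ and the coefficients of the $\Phi_i$ are integral. We number the equations so that $\dim Z_1\leq\ldots\leq\dim Z_k$.

\begin{lemma}\label{fibre}
After deleting a subset $\cE_i$ of negligible density from $\Lambda[O(B)]$, the map $\Phi_i$ does not vanish, and its fibres have at most $T_0B^{D-\delta_id_i}$ elements.
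\end{lemma}

\begin{proof}
This is clear if $\Phi_i$ is linear. Otherwise, after scaling and an injective linear substitution, we may assume that
$$\Phi_i=x_0^2-ax_1^2+\Phi'(x_2,\ldots,x_r),$$
with integral coefficients and $a\neq0$. Delete the points where $\Phi_i$ or $x_0^2-ax_1^2$ vanishes. The size of the fibre over $b$ is then $O(B^{D-2d_i})$ times an average of translates of $r_L1_{b\neq0}$, where $L=F[u]/(u^2-a)$. By Lemma \ref{moments}, each moment of this average is bounded by a power of $\log B$. So the fibres that are too large have negligible total density.
\end{proof}

For $iJ<j<(i+1)J$ let $\cA_j\subset\cO_i$ be a multiplier set of size $T_j$. Let $A_i$ be the product of these $T_j$, and put $Y_i=B^{\delta_i}/A_i$. Given functions $\beta_i$ on $\cO_i$ vanishing at $0$, let $R_i$ be the convolution of $\beta_i$ with these $J-1$ sets. For a progression $\cP\subset\Lambda[O(B)]$ define
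$$\Sigma(\beta_1,\ldots,\beta_k)=\sum_{x\in\cP}\prod_{i=1}^kR_i(\Phi_i(x)).$$

\begin{theorem}\label{inverse}
Let $J$ and $M$ be sufficiently large in terms of $\Phi_1,\ldots,\Phi_k$. If each $\beta_i$ has range $Y_i$ and $|\Sigma(\beta_1,\ldots,\beta_k)|\geq B^D/T_J$, then each $\beta_i$ is $T_{(i+1)J}$-biased.
\end{theorem}

\begin{proof}
We show by induction on $i$ that there is a progression $\cP_i\subset\cP$ with
\begin{equation}\label{ind}
\Big|\sum_{x\in\cP_i}R_i(\Phi_i(x))g(x)\Big|\geq B^D/T_{iJ},\qquad g(x)=\prod_{j>i}R_j(\Phi_j(x)),
\end{equation}
and deduce from this that $\beta_i$ is biased. For $i=1$, (\ref{ind}) is the hypothesis. Put $T=T_{iJ}$ and $T'=T_{(i+1)J-1}$. Let $\Sigma_i(\beta)$ be the sum in (\ref{ind}) with $\beta$ in place of $\beta_i$.

We claim that any $\beta$ of range $Y_i$ with $\beta(0)=0$ and $|\Sigma_i(\beta)|\geq B^D/T^5$ is $T'$-biased. Let $\ell$ be an integral linear map with kernel $Z_i$. We take $\ell=\Phi_i$ in the linear case, and a map onto some $F^m$ in the quadratic case. For $j>i$, either $Z_j=Z_i$ or $\ell(Z_j)\neq0$. The factors of the second kind agree on $\cP_i$ with $Z_j$-invariant functions on $\Lambda/p\Lambda$, where $p\asymp B$. The product of the other factors, including the $i$-th, agrees on $\cP_i$ with $f\circ\ell$ for a function $f$ of range $B$. Both statements hold up to logarithmic normalisations.

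Removing the cut-off to $\cP_i$ gives $\|f\|_\bH\gtrsim1$, where $\bH$ consists of the non-zero spaces $\ell(Z_j)$ and two copies of the whole space. In the linear case $f$ is the convolution of $\beta$ with the multiplier sets, so the claim follows from Proposition \ref{typeII}. In the quadratic case we first apply Proposition \ref{quad}, as Condition II allows. In particular, $\beta_i$ is $T'$-biased.

To continue the induction, let $a$ run over products of one element from each of the sets $\cA_j$ with $iJ<j<(i+1)J$, and put
$$\phi(b)=T^{-2}B^{\delta_id_i-D}\,\E_a\sum_{x\in\cP_i\setminus\cE_i,\ \Phi_i(x)=ab}g(x).$$
By Lemma \ref{fibre}, $\phi$ has range $Y_i$ and vanishes at $0$. Up to a negligible error,
$$B^{-D}\Sigma_i(\beta)=T^{2+o(1)}Y_i^{-d_i}\sum_b\beta(b)\phi(b).$$
Taking $\beta=\beta_i$ and using the Cauchy--Schwarz inequality gives $\sum|\phi|^2\geq T^{-6-o(1)}Y_i^{d_i}$. So the claim applies to $\beta=\overline\phi$. Since $A_i\leq T'^2$, there are $a$, $\psi$ and $q\leq T'$ with $\|q\psi\|\leq T'/Y_i$ such that
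$$\Big|\sum_{x\in\cP_i,\ a\mid\Phi_i(x)}g(x)\,e\big(\psi(\Phi_i(x)/a)\big)\Big|\geq T'^{-O(1)}B^D.$$
Split $\cP_i$ into $T'^{O(1)}$ progressions, each lying in one class modulo $q\,\Nm\,a$ and having diameter at most $BT'^{-C}$, with $C$ large. On each of them the divisibility condition is constant, and the exponential varies by $O(T'^{1-C})$. One of them is the required $\cP_{i+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Fix $J$ and $M$ as in Theorem \ref{inverse}, with $M$ larger than $k+2$ and all the $d_i$. We are given a point of $\prod_\nu\cY(F_\nu)$. Write $(x_p,y_{i,p})$ for its component over $F\otimes\Q_p$, including $p=\infty$. We must approximate it at infinity and at a finite set $S$ of primes, which we may assume to contain all primes up to a large constant. Write $N_i=N_{L_i/E_i}$.

The group $\Q^*$ acts on $\cY$ by $(x,y_i)\mapsto(\lambda^nx,\lambda^{\delta_i}y_i)$. So we may assume that the components at $S$ are integral. Let $W$ be a high power of $\prod_{p\in S}p$, and take $B=\lambda^n$ for a large integer $\lambda\equiv1\bmod W$. It suffices to find an integral solution of (\ref{torsor}) that is congruent to the given point modulo $W$, and for which $(x/B,y_i/\lambda^{\delta_i})$ is close to $(x_\infty,y_{i,\infty})$.

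\smallskip
\emph{The multiplier sets.} Write $L_i=L_i'\times L_i''$, where $L_i'$ is a field of degree $n_i$ over $E_i$. Let $\eps>0$ be a small constant, and let $iJ<j<(i+1)J$. By the prime number theorem of Hecke and Mitsui \cite{Mit}, there are $\gg T_j^{d_i}/\log T_j$ integers $\pi$ of $L_i'$ with
$$\pi\equiv1\bmod W,\qquad|T_j^{-1/n_i}\pi-1|<\eps,$$
whose absolute norms are distinct primes. Let $\cA_j$ be the set of the elements $N_i(\pi,1)$. It is a multiplier set of size $T_j$.

\smallskip
\emph{The weights.} Put $z=\exp((\log B)^{1/3})$, which exceeds every fixed power of $T_0$. Define
$$\Omega_{i,p}=y_{i,p}(1+W\cO_{L_i}\otimes\Z_p)\quad(p\in S),\qquad
\Omega_{i,p}=(\cO_{L_i}\otimes\Z_p)^*\quad(p\notin S),$$
and $\Omega_{i,p}'=\varrho_iN_i(\Omega_{i,p})$. For $p\notin S$ we have $\Omega_{i,p}'=(\cO_i\otimes\Z_p)^*$, since $L_i/E_i$ is unramified above $p$. All these sets are cosets of compact open multiplicative groups. So $\varrho_iN_i$ carries the uniform measure on $\Omega_{i,p}$ to that on $\Omega_{i,p}'$.

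Choose a smooth function $\chi_i:L_i\otimes\R\to[0,1]$ that is positive at $y_{i,\infty}$ and supported close to it. The map $\varrho_iN_i$ is a submersion there. So it carries $\chi_i\,dy$ to a measure $\widetilde\chi_i\,db$, where $\widetilde\chi_i$ is smooth, compactly supported, and positive at $\Phi_i(x_\infty)$. Here the measures give the rings of integers covolume $1$. The element $\xi_i=\lambda^{\delta_i}(A_i^{-1/n_i},1)$ of $L_i\otimes\R$ has norm $Y_i$. For $b\in\cO_i$ put
\begin{align*}
\beta_i(b)&=\sum_{y\in\cO_{L_i},\ \varrho_iN_i(y)=b}\chi_i(y/\xi_i)\prod_{p\leq z}1_{\Omega_{i,p}}(y),\\
\beta_i^\sharp(b)&=\widetilde\chi_i(b/Y_i)\prod_{p\leq z}\frac{{\rm vol}\,\Omega_{i,p}}{{\rm vol}\,\Omega_{i,p}'}1_{\Omega_{i,p}'}(b).
\end{align*}
The product of the volume ratios lies between two fixed powers of $\log B$.

\smallskip
\emph{Comparison of the weights.} Let $T=T_{(k+1)J}$, and suppose that $\|q\psi\|\leq T/Y_i$ with $q\leq T$. Write $\psi=\psi_0+\psi_1$ as before. Split the sums defining $\widehat{\beta_i}(\psi)$ and $\widehat{\beta_i^\sharp}(\psi)$ into boxes of relative size $1/z$, and into classes modulo $q$ times a fixed power of $W$. Apply Lemma \ref{sieve} to each part. By the two statements about measures above, both sums equal
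$$Y_i^{d_i}\int_{\prod_{p\leq z}\Omega_{i,p}}e\big(\psi_0(\varrho_iN_i(y))\big)\,dy
\int_{L_i\otimes\R}\chi_i(y)\,e\big(Y_i\psi_1(\varrho_iN_i(y))\big)\,dy,$$
up to a negligible multiple of $Y_i^{d_i}$.

Let $\beta_i^*$ equal $\beta_i$ where $\beta_i\leq T_0$, and $0$ elsewhere. By Lemma \ref{moments}, $\sum_b(\beta_i-\beta_i^*)(b)$ is also a negligible multiple of $Y_i^{d_i}$. Hence $(\beta_i^*-\beta_i^\sharp)/T_0$ has range $Y_i$ and is not $T$-biased. Exchanging the functions one at a time and applying Theorem \ref{inverse}, we obtain
\begin{equation}\label{transfer}
|\Sigma(\beta_1^*,\ldots,\beta_k^*)-\Sigma(\beta_1^\sharp,\ldots,\beta_k^\sharp)|\leq kT_0^kB^D/T_J\leq B^D/T_0.
\end{equation}

\smallskip
\emph{The main term.} Let $\cP$ be the set of $x\in\Lambda$ with $|x/B-x_\infty|\leq\eps$ that are congruent to $(x_p)_{p\in S}$ modulo a fixed power of $W$. Take this power so high that $\Phi_i(x)\in\Omega_{i,p}'$ for all $x\in\cP$ and $p\in S$. Fix an element $a_j$ of each $\cA_j$, and let $a^{(i)}$ be the product of those with $iJ<j<(i+1)J$. The primes $p_j=\Nm\,a_j$ are distinct, lie outside $S$, and are less than $z$.

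For $x\in\cP$ the element $b=\Phi_i(x)/a^{(i)}$ lies in $\Omega_{i,p}'$ for all $p\in S$. It also satisfies $\widetilde\chi_i(b/Y_i)\gg1$ if $\eps$ is small. It remains to require that each $\Phi_i(x)/a^{(i)}$ be a unit at every $p\leq z$ outside $S$. If $p$ is none of the $p_j$, this is a condition modulo $p$ of positive density $1-O(1/p)$.

Let $p=p_j$, with $iJ<j<(i+1)J$. Regard the conjugates of $\Phi_1,\ldots,\Phi_k$ over $\Q$ as polynomials in $D$ variables. They are absolutely irreducible. They are pairwise non-proportional, by Condition II and the surjectivity of the linear maps. Both properties persist under reduction at primes outside $S$. One of the reductions is $\Phi_i$ modulo $a_j$, a linear form or a quadratic form of rank at least $3$ over ${\mathbb F}_p$. It has $p^{D-1}+O(p^{D-2})$ non-singular zeros at which no other reduction vanishes. At a proportion $1-1/p$ of their lifts modulo $p^2$, the element $a_j$ divides $\Phi_i(x)$ exactly once. So the required condition modulo $p^2$ has density at least $1/(2p)$.

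By Lemma \ref{sieve}, the tuple $(a_j)$ contributes $\gg B^D(\log B)^{-C}\prod_jp_j^{-1}$ to $\Sigma(\beta_1^\sharp,\ldots,\beta_k^\sharp)$, for a constant $C$. Since $\sum_{a\in\cA_j}1/\Nm\,a\gg1/\log B$, the whole sum is at least $B^D(\log B)^{-C'}$ for a constant $C'$. By (\ref{transfer}), we have $\Sigma(\beta_1^*,\ldots,\beta_k^*)>0$ for large $B$.

A positive term of this sum gives $x\in\cP$ with $\Phi_i(x)=\varrho_iN_i(y_i)\neq0$ for all $i$. Here $y_i$ is the product of an element counted by $\beta_i$ and of one element $(\pi,1)$ for each $j$ with $iJ<j<(i+1)J$. Thus $y_i\in\Omega_{i,p}$ for $p\in S$, and $y_i/\lambda^{\delta_i}$ is within $O(\eps)$ of the support of $\chi_i$. This is the required solution. \qed

\end{document}
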